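\documentclass[11pt]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{thmA}{Theorem~A}
\newtheorem*{corB}{Corollary~B}
\newtheorem*{thmC}{Theorem~C}
\newtheorem*{corD}{Corollary~D}
\newtheorem*{propE}{Proposition~E}

\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}

\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\s}{\sigma}
\newcommand{\g}{\gamma}
\newcommand{\la}{\lambda}
\newcommand{\eps}{\varepsilon}
\newcommand{\cu}{\subseteq}
\newcommand{\mc}{\mathcal}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\Isom}{Isom}

\begin{document}

\title[The Haagerup property and locally compact median spaces]{The Haagerup property and\\ locally compact median spaces}
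\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a locally compact, second countable group has the Haagerup property if and only if it acts properly on a complete, geodesic, \emph{locally compact} median space. The space can even be taken to be Gromov hyperbolic. Thus, while finite rank forces a Tits alternative, local compactness places no restriction on the groups that act properly on a median space. The proof takes the median hull of a family of Gaussian densities and controls it by means of the functional Blaschke-Santal\'o inequality.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction.}

Median spaces include real trees, ${\rm CAT}(0)$ cube complexes with the $\ell^1$ metric, and all $L^1$ spaces. What an action on a median space says about a group depends on how large the space is allowed to be, and the two extreme cases are well understood.

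With no finiteness assumption, one recovers an analytic notion. By work of Cherix-Martin-Valette \cite{CMV} and Chatterji-Dru\c tu-Haglund \cite{CDH}, a group acts properly on a median space exactly when it has the \emph{Haagerup property}, that is, when it acts properly by affine isometries on a Hilbert space. This covers all amenable groups, as well as the Lie groups $SO(n,1)$ and $SU(n,1)$; see \cite{CCJJV}. Here and below, actions are continuous and isometric, and \emph{proper} means metrically proper.

At the other extreme are the spaces of finite rank. Extending results on cube complexes \cite{SW,CS}, Fioravanti proved a Tits alternative in this setting: a group that acts properly on a complete, finite rank median space either has a nonabelian free subgroup or is virtually (locally finite)-by-abelian \cite{Fio}.

The natural intermediate finiteness condition is local compactness. We will work with \emph{proper} metric spaces, those whose closed balls are compact; for complete geodesic spaces this is the same condition. Proper median spaces of infinite rank do arise in nature. Chatterji and Dru\c tu showed that real hyperbolic space lies at finite Hausdorff distance from one, and that complex hyperbolic space behaves differently \cite{CD}. Farley constructed a proper action of Thompson's group $F$ on a locally finite ${\rm CAT}(0)$ cube complex \cite{Farley}, so the Tits alternative cannot carry over unchanged. These constructions rely on very specific geometry, however. The general constructions in \cite{CMV,CDH} give no control on local compactness, and one might expect proper median spaces to single out a much smaller class of groups.

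We show that they do not.

\begin{thmA}
For a locally compact, second countable group $G$, the following are equivalent.
\begin{enumerate}
\item $G$ has the Haagerup property.
\item $G$ acts properly on a proper median space.
\item $G$ is isomorphic to a closed subgroup of $\Isom X$, for a proper, geodesic, Gromov hyperbolic median space $X$.
\end{enumerate}
\end{thmA}

The new implications are $(1)\Rightarrow(2)$ and $(1)\Rightarrow(3)$. The spaces in part~(3) are compact at bounded scales, and their asymptotic cones are real trees. Even together, then, these two properties recover no part of the Tits alternative in \cite{Fio}.

\begin{corB}
Every countable amenable group acts properly on a proper, geodesic, Gromov hyperbolic median space; the action is free if the group is torsion-free. The groups $SU(n,1)$ and their closed subgroups also act properly on such spaces.
\end{corB}

Corollary~B applies to Grigorchuk's torsion group \cite{Gri} and to the finitely generated, infinite, simple, amenable groups of \cite{JM}. It also applies to the integral Heisenberg group, which acts properly on no ${\rm CAT}(0)$ cube complex of any dimension \cite{Haglund}.

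Behind Theorem~A is a statement about metric spaces. Call a subset of a Hilbert space \emph{boundedly precompact} if its bounded subsets are relatively compact. Orbits of proper affine actions have this property.

\begin{thmC}
Let $Y$ be a nonempty, boundedly precompact subset of a separable real Hilbert space $H$, and let $0<\alpha<1$. With the metric $|x-y|^{\alpha}$, the set $Y$ embeds isometrically in a proper, geodesic median space $X$. The group of affine isometries of $H$ that preserve $Y$ acts on $X$, and the embedding is equivariant.
\end{thmC}

\begin{corD}
A proper metric space coarsely embeds in a Hilbert space if and only if it coarsely embeds in a proper, geodesic median space.
\end{corD}

Let us describe the proof. The classical passage from $H$ to $L^1$, used for instance in \cite{RS}, sends $x\in H$ to a centred Gaussian variable $W_x$ of variance $|x|^2$. This cannot work here. If $y\neq 0$ and the vectors $y,x_1,x_2,\dots$ are orthogonal with $|x_n|\to\infty$, the medians of $0$, $W_y$ and $W_{x_n}$ stay bounded and have no convergent subsequence. Far away points thus create noncompactness near the origin.

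We replace $W_x$ by the densities $\exp(\la W_x-\la^2|x|^2/2)$, at all scales $\la>0$ simultaneously. When $H$ has finite dimension, this amounts to using round spheres as walls, in place of hyperplanes. These densities and their translation invariance are familiar from the theory of Brown-Resnick processes \cite{KSH}.

Two observations then drive the argument. First, an iterated median of densities is described by a family of finite sets that \emph{pairwise intersect}. This is exactly the hypothesis needed for the functional Blaschke-Santal\'o inequality, which gives bounds independent of the number of points involved. Secondly, the scale at which an iterated median crosses a given threshold is a Lipschitz function of the Gaussian variable, with gradient in
\[\left\{\frac{2x}{1+|x|^2}\ \Big|\ x\in Y\right\}\cup\{0\}.\]
This set is relatively compact even when $Y$ is unbounded, so far away points have almost deterministic thresholds. For hyperbolicity, we show that a suitable version of $X$ stays at bounded distance from a subset of a horoball in real hyperbolic space, possibly of infinite dimension. This last step is an analogue of the bounded distance theorem in \cite{CD}.

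The theory in \cite{Fio} is built on halfspaces with nonempty interior, and much of what is known in infinite rank assumes local convexity or a related separation property \cite{Fio2,CM}. Local compactness does not provide local convexity.

\begin{propE}
There is a proper, geodesic, Gromov hyperbolic median space with a point all of whose neighbourhoods have unbounded convex hull.
\end{propE}

We stress what is not proved here. The actions that we construct for Theorem~A fix a point at infinity. We do not know whether a group without nonabelian free subgroups, acting on a proper median space, must preserve a probability measure on its horofunction compactification. Our spaces are not cocompact, and the Tits alternative for ${\rm CAT}(0)$ groups, which is among the motivations of \cite{Fio}, is not settled by these methods.

{\bf Structure of the paper.} Section~\ref{prelims} collects the facts that we need on median spaces and Gaussian measures. In Section~\ref{hulls} we construct the spaces. Section~\ref{families} contains the main estimate, which is used in Section~\ref{compactness} to prove local compactness and in Section~\ref{hyperbolicity} to prove hyperbolicity. In Section~\ref{conclusion} we deduce the results stated above.

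\section{Preliminaries.}\label{prelims}

\subsection{Median spaces.}

In a metric space $X$, the \emph{interval} $I(x,y)$ consists of the points $z$ with $d(x,z)+d(z,y)=d(x,y)$. The space is \emph{median} if the three intervals determined by any points $x,y,z$ have exactly one common point $m(x,y,z)$. The map $m$ is then $1$-Lipschitz in each variable. A subset is \emph{convex} if it contains the interval between any two of its points. We refer to \cite{CDH} for background.

Write $\wedge$ and $\vee$ for the pointwise minimum and maximum of functions. Every real $L^1$ space is median, with
\begin{equation}\label{median}
m(f,g,h)=(f\wedge g)\vee(g\wedge h)\vee(h\wedge f).
\end{equation}
A closed subset that is stable under this operation is a complete median space.

We say that $X$ is \emph{chain-connected} if, for every $\eps>0$, any two points are joined by a finite sequence with steps of length at most $\eps$.

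\begin{lem}\label{chains}
A complete, chain-connected median space is geodesic.
\end{lem}
\begin{proof}
By Menger's Theorem \cite{Blumenthal}, a complete metric space is geodesic provided that $I(x,y)\neq\{x,y\}$ whenever $x\neq y$. If we had $I(x,y)=\{x,y\}$, the $1$-Lipschitz map $m(x,y,\cdot)$ would take only the values $x$ and $y$. It would be constant along any sequence with steps shorter than $d(x,y)$. No such sequence could join $x$ to $y$.
\end{proof}

\subsection{Gaussian measures.}

Let $H$ be a separable real Hilbert space. Fix a probability space $(\Omega,\g)$ and a linear map $x\mapsto W_x$ from $H$ to $L^2(\g)$ such that $W_x$ is a centred Gaussian variable of variance $|x|^2$. Set
\[E_x:=\exp\left(W_x-\tfrac12|x|^2\right).\]
We have $\int E_x\,d\g=1$ and $\int E_x^2\,d\g=e^{|x|^2}$. The norm of $L^1(\g)$ is denoted by $\|\cdot\|_1$.

Most of our computations involve finitely many vectors, lying in a finite dimensional subspace $V\cu H$. We may then take $\Omega=V$ and $W_x(v)=\langle v,x\rangle$, with $\g$ the standard Gaussian measure on $V$. If $\varphi$ is the density of $\g$, we have $E_x(v)\varphi(v)=\varphi(v-x)$.

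\begin{lem}\label{invariance}
Let $\Phi\colon(0,\infty)^n\to[0,\infty)$ be continuous and positively homogeneous of degree one. The integral $\int\Phi(E_{x_1},\dots,E_{x_n})\,d\g$ does not change when an affine isometry of $H$ is applied to $x_1,\dots,x_n$.
\end{lem}
\begin{proof}
The joint law of the variables $E_{x_i}$ depends only on the Gram matrix of the $x_i$; this deals with linear isometries. For the translation by $b$, choose $V$ containing $b$ and all the $x_i$. By homogeneity, the integral equals
\[\int_V\Phi\big(\varphi(v-x_1),\dots,\varphi(v-x_n)\big)\,dv,\]
and Lebesgue measure is translation invariant.
\end{proof}

In particular, a one-dimensional computation gives
\begin{equation}\label{theta}
\|E_x-E_y\|_1=\theta(|x-y|),\qquad \theta(r):=\frac{2}{\sqrt{2\pi}}\int_{-r/2}^{r/2}e^{-u^2/2}\,du.
\end{equation}
The function $\theta$ is strictly increasing and satisfies
\begin{equation}\label{theta bounds}
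\theta(r)\leq\min\{2,r\},\qquad 2-\theta(r)\leq 2e^{-r^2/8},\qquad \theta'(0)>0.
\end{equation}

We will use three known inequalities. It is essential that they lead to no dependence on the dimension.

\begin{thm}\label{inequalities}
Let $\g$ be the standard Gaussian measure on $\R^n$.
\begin{enumerate}
\item {\rm (Poincar\'e.)} An $L$-Lipschitz function $\R^n\to\R$ has variance at most $L^2$ with respect to $\g$.
\item {\rm (Concentration.)} If $A\cu\R^n$ is closed and $\g(A)>0$, then
\[\int e^{d(v,A)^2/4}\,d\g(v)\leq\frac{1}{\g(A)}.\]
\item {\rm (Functional Blaschke-Santal\'o.)} Let $f,g\colon\R^n\to[0,\infty)$ be integrable Borel functions with $f(v)g(v')\leq e^{-\langle v,v'\rangle}$ for all $v,v'$. If the measure $f(v)\,dv$ has barycentre $0$, then
\[\int f(v)\,dv\cdot\int g(v)\,dv\leq(2\pi)^n.\]
\end{enumerate}
\end{thm}

For part~(1) see \cite{Ledoux}, and for part~(2) see \cite{Maurey}. Part~(3) is due to Ball for even functions and to Artstein-Avidan, Klartag and Milman in general \cite{AKM}; we quote it in the form given by Lehec \cite{Lehec}.

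\section{Gaussian median hulls.}\label{hulls}

A \emph{weight} is a Borel measure $\s$ on $(0,\infty)$ that has no atoms, has infinite total mass, and satisfies $\int\min\{1,\la\}\,d\s(\la)<\infty$. Thus $\s([t,\infty))<\infty$ and $\s((0,t))=\infty$ for every $t>0$. Fix a weight $\s$ and a nonempty subset $Y\cu H$.

For a function $f$ on $(0,\infty)\times\Omega$, we write $f_\la:=f(\la,\cdot)$ and
\[\|f\|:=\int\|f_\la\|_1\,d\s(\la).\]
Let $\mc{L}$ be the space of measurable real functions with $\|f-1\|<\infty$, modulo null sets, with the metric $\|f-g\|$. This is a translate of $L^1(\s\otimes\g)$, so it is a complete median space with median \eqref{median}.

For $x\in H$, define $\ell_x\in\mc{L}$ by $(\ell_x)_\la:=E_{\la x}$. Note that $\ell_0=1$. By \eqref{theta},
\begin{equation}\label{rho}
\|\ell_x-\ell_y\|=\rho(|x-y|),\qquad \rho(r):=\int\theta(\la r)\,d\s(\la).
\end{equation}
The function $\rho$ is finite, continuous and strictly increasing, with $\rho(0)=0$. It is unbounded because $\s$ has infinite mass.

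\begin{defn}\label{terms}
A \emph{term} is a function of the form
\begin{equation}\label{term}
p_\la=\max_{1\leq k\leq n}\Big(\one_{\{\la<t_k\}}\cdot\min_{x\in I_k}E_{\la x}\Big),
\end{equation}
where $n\geq 1$, $t_k\in(0,\infty]$, and the $I_k$ are finite subsets of $Y$ with $I_j\cap I_k\neq\emptyset$ for all $j,k$. We denote the set of terms by $\mc{P}$, and its closure in $\mc{L}$ by $X=X(Y,\s)$.
\end{defn}

A term will always come with a chosen expression \eqref{term}, so that $p_\la$ is defined for every $\la>0$. Terms do lie in $\mc{L}$, because
\begin{equation}\label{crude}
\|p_\la-1\|_1\leq\one_{\{\la\geq\min_k t_k\}}+\sum_{x\in\bigcup_k I_k}\theta(\la|x|).
\end{equation}
For $x\in Y$, the function $\ell_x$ is a term. If $p$ is a term and $t\in(0,\infty]$, so is its \emph{truncation} $p^t:=\one_{\{\la<t\}}\cdot p$.

\begin{prop}\label{basic}
The space $X$ is complete, median and geodesic.
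\end{prop}
\begin{proof}
Consider three terms. By distributivity, their median \eqref{median} has the form \eqref{term}, where each set is a union $I\cup J$ of sets taken from two of the three terms. Any two such unions involve a common term, so they intersect. Hence $\mc{P}$ is stable under medians, and so is its closure.

If $p\in\mc{P}$ involves $N$ points of $Y$, then $\|p^t-p^s\|\leq N\s([s,t))$ for $s<t$. As $\s$ has no atoms, $t\mapsto p^t$ is a continuous path on $(0,\infty]$, and it ends at $p$. Given another term $q$, we have
\[\|p^t-q^t\|=\int_{(0,t)}\|p_\la-q_\la\|_1\,d\s(\la)\longrightarrow 0\quad\text{as }t\to 0.\]
Thus $\mc{P}$ and $X$ are chain-connected, and Lemma~\ref{chains} applies.
\end{proof}

\begin{prop}\label{action}
Let a topological group $G$ act continuously on $H$ by affine isometries that preserve $Y$. Then $G$ acts continuously and isometrically on $X$, with $g\ell_x=\ell_{gx}$ for all $x\in Y$.
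\end{prop}
\begin{proof}
Given a term $p$, define $gp$ by replacing each $I_k$ with $gI_k$. For terms $p,q$ and a fixed $\la$, the function $|p_\la-q_\la|$ is a continuous, homogeneous function of degree one in finitely many variables $E_{\la x}$. Applying Lemma~\ref{invariance} to the affine isometry $u\mapsto\la g(u/\la)$ and integrating in $\la$, we get $\|gp-gq\|=\|p-q\|$. In particular, the point $gp\in\mc{L}$ does not depend on the expression chosen for $p$. We obtain an isometric action on $\mc{P}$, which extends to $X$. It is continuous because
\[\|gp-p\|\leq\sum_{x\in\bigcup_k I_k}\rho(|gx-x|).\qedhere\]
\end{proof}

\section{Intersecting families.}\label{families}

The bound \eqref{crude} deteriorates with the number of points in a term. We now obtain bounds that do not.

\begin{lem}\label{santalo}
Let $I_1,\dots,I_n$ be finite subsets of $H$, with $n\geq 1$ and $I_j\cap I_k\neq\emptyset$ for all $j,k$. Set $P:=\max_k\min_{x\in I_k}E_x$. There exists $z\in H$ such that
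\[\int\frac{P^2}{E_z}\,d\g\leq 1.\]
In particular, $\int P\,d\g\leq 1$.
\end{lem}
\begin{proof}
We work in a finite dimensional subspace $V$ containing all the $I_k$. The function $P$ is positive and bounded above by a finite sum of exponentials. Hence
\[J(z):=\int\frac{P^2}{E_z}\,d\g=\int P(v)^2\,e^{|z|^2/2-\langle v,z\rangle}\,d\g(v)\]
is a smooth function of $z\in V$. If $b$ is the barycentre of $P^2\,d\g$, Jensen's inequality gives $J(z)\geq J(0)\,e^{|z|^2/2-\langle b,z\rangle}$. Thus $J$ attains its minimum at some point $z$.

Set $Q:=\max_k\min_{x\in I_k}E_{x-z}$. From $E_x(z+v)=E_z(z+v)E_{x-z}(v)$ we get $P(z+v)=E_z(z+v)Q(v)$. Translating the variable of integration by $z$, we find
\[J(z)=\int Q^2\,d\g,\qquad 0=\nabla J(z)=-\int v\,Q(v)^2\,d\g(v).\]
So $f(v):=Q(v)^2e^{-|v|^2/2}$ has barycentre $0$.

Given $v,v'\in V$, choose indices $j,k$ realising the maxima that define $Q(v)$ and $Q(-v')$. Pick $x\in I_j\cap I_k$ and write $u:=x-z$. Then
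\[Q(v)Q(-v')\leq E_u(v)E_u(-v')=e^{\langle v-v',u\rangle-|u|^2}\leq e^{|v-v'|^2/4}.\]
Squaring, we obtain $f(v)f(-v')\leq e^{-\langle v,v'\rangle}$. Part~(3) of Theorem~\ref{inequalities}, with $g(v):=f(-v)$, now gives $J(z)^2\leq 1$. The last assertion follows from the Cauchy-Schwarz inequality, since $\int E_z\,d\g=1$.
\end{proof}

The \emph{mass} of a term $p$ at scale $\la$ is $a_p(\la):=\int p_\la\,d\g$. By Lemma~\ref{santalo},
\begin{equation}\label{mass}
0\leq a_p(\la)\leq 1.
\end{equation}
Our main estimate says that, if a term has definite mass at one value of $\la$, then it is close to a single density at all much smaller values.

\begin{prop}\label{main estimate}
Let $p\in\mc{P}$ and $\la_0>0$. Suppose that $a:=a_p(\la_0)>0$, and set $\kappa:=\log(2/a)$. There exist $z\in H$ and $y\in Y$ such that:
\begin{enumerate}
\item $\int p_{\la_0}^2/E_{\la_0z}\,d\g\leq 1$;
\item $\|p_\la-E_{\la z}\|_1\leq 18\kappa\la/\la_0$ for every $\la>0$;
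\item $|y-z|\leq 6\kappa/\la_0$.
\end{enumerate}
\end{prop}
\begin{proof}
Lemma~\ref{santalo}, applied to the sets $\la_0I_k$ with $t_k>\la_0$, provides a point $z$ satisfying~(1). Replace $Y$ by $\la_0(Y-z)$, each $I_k$ by $\la_0(I_k-z)$, and each $t_k$ by $t_k/\la_0$. By Lemma~\ref{invariance}, this reduces (2) and (3) to the case when $\la_0=1$ and $z=0$. We work in a finite dimensional subspace $V$ containing all the $I_k$. Note that $\kappa\geq\log 2$.

Consider the closed set
\[A:=\{v\in V\mid p_1(v)\geq e^{-\kappa}\}.\]
Since $e^{-\kappa}=a/2$ and $\int p_1^2\,d\g\leq 1$, we have $a\leq a/2+\g(A)^{1/2}$. Hence $\g(A)\geq e^{-2\kappa}$. Writing $\delta(v):=d(v,A)$, part~(2) of Theorem~\ref{inequalities} and Jensen's inequality give
\begin{equation}\label{delta}
\int e^{\delta^2/4}\,d\g\leq e^{2\kappa},\qquad\int\delta^2\,d\g\leq 8\kappa.
\end{equation}
For each $v'\in A$, there is an index $k$ with $t_k>1$ and
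\begin{equation}\label{witness}
\langle v',x\rangle\geq\tfrac12|x|^2-\kappa\quad\text{for all }x\in I_k.
\end{equation}

We prove (2). If $\la>1/2$, it follows from \eqref{mass}, as $9\kappa\geq 2$. Suppose that $\la\leq 1/2$. Given $v\in V$, choose a closest point $v'\in A$ and an index $k$ as in \eqref{witness}. For every $x\in I_k$,
\[\langle v,x\rangle-\tfrac{\la}{2}|x|^2\geq\tfrac14|x|^2-\delta(v)|x|-\kappa\geq-\delta(v)^2-\kappa.\]
As $\la<t_k$, it follows that
\[p_\la(v)\geq e^{-\la(\delta(v)^2+\kappa)}\geq 1-\la\big(\delta(v)^2+\kappa\big).\]
By \eqref{delta}, the positive part of $1-p_\la$ has integral at most $9\kappa\la$. Using \eqref{mass},
\[\|p_\la-1\|_1=2\int(1-p_\la)^+\,d\g+a_p(\la)-1\leq 18\kappa\la.\]

We now prove (3). The set $-A$ has measure at least $e^{-2\kappa}$. By the first inequality in \eqref{delta}, it contains a point where $e^{\delta^2/4}\leq e^{4\kappa}$. Thus there exist $v',v''\in A$ with $|v'+v''|^2\leq 16\kappa$. The sets associated to $v'$ and $v''$ by \eqref{witness} have a common point $y\in Y$. Adding the two inequalities,
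\[|y|^2-2\kappa\leq\langle v'+v'',y\rangle\leq 8\kappa+\tfrac12|y|^2.\]
Hence $|y|^2\leq 20\kappa\leq 36\kappa^2$.
\end{proof}

\section{Local compactness.}\label{compactness}

This section is devoted to the following result.

\begin{thm}\label{proper}
If $Y$ is boundedly precompact, then $X(Y,\s)$ is proper.
\end{thm}

Fix $R>0$ and set $\mc{P}_R:=\{p\in\mc{P}\mid\|p-1\|\leq R\}$. It suffices to show that $\mc{P}_R$ is relatively compact in $\mc{L}$. We first prove that no mass can escape, either in the variable $\la$ or in the Gaussian variable. This requires no assumption on $Y$.

\begin{lem}\label{no escape}
\begin{enumerate}
\item There is a constant $C$ such that $\|p_\la-1\|_1\leq\min\{2,C\la\}$ for all $p\in\mc{P}_R$ and $\la>0$.
\item For each $\la_1>0$, the family $\{p_{\la_1}\mid p\in\mc{P}_R\}$ is uniformly integrable with respect to $\g$.
\end{enumerate}
\end{lem}
\begin{proof}
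Choose $b\in(0,1)$ with $\s([b,1])>2R$. For each $p\in\mc{P}_R$, there is $\la_0\in[b,1]$ with $\|p_{\la_0}-1\|_1\leq 1/2$, and hence $a_p(\la_0)\geq 1/2$. As $18\log 4<25$, Proposition~\ref{main estimate} and \eqref{mass} yield $z\in H$ with
\[\|p_\la-E_{\la z}\|_1\leq\min\{2,25\la/b\}\quad\text{for all }\la>0.\]
Therefore
\[\rho(|z|)=\|\ell_z-1\|\leq R+\int\min\{2,25\la/b\}\,d\s(\la).\]
Since $\rho$ is increasing and unbounded, we have $|z|\leq D$ for a constant $D$ independent of $p$. By \eqref{theta bounds} and \eqref{mass}, part~(1) holds with $C:=25/b+D$.

For part~(2), fix $\eps\in(0,1)$. We must show that $\int_Bp_{\la_1}\,d\g\leq\eps$ for all $p\in\mc{P}_R$, whenever $\g(B)$ is small enough. We may assume that $a_p(\la_1)\geq\eps$. Let $z$ now be the point provided by Proposition~\ref{main estimate} at the scale $\la_1$. Together with part~(1), the proposition gives
\[\theta(\la|z|)=\|E_{\la z}-1\|_1\leq\big(C+18\log(2/\eps)/\la_1\big)\,\la\quad\text{for all }\la>0.\]
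Divide by $\la$ and let $\la\to 0$. As $\theta'(0)>0$, we obtain $|z|\leq D'$, with $D'$ independent of $p$. Two applications of the Cauchy-Schwarz inequality yield
\[\int_Bp_{\la_1}\,d\g\leq\left(\int\frac{p_{\la_1}^2}{E_{\la_1z}}\,d\g\right)^{1/2}\left(\int_BE_{\la_1z}\,d\g\right)^{1/2}\leq\g(B)^{1/4}\,e^{(\la_1D')^2/4}.\]
This is at most $\eps$ when $\g(B)$ is small.
\end{proof}

Next we produce subsequences that converge almost everywhere.

\begin{lem}\label{lattice}
Let $K$ be a relatively compact subset of the closed unit ball of $H$. Let $\mc{T}$ be the set of finite maxima of finite minima of functions $W_u+c$, with $u\in K$ and $c\in\R$. Every sequence in $\mc{T}$ has a subsequence that converges $\g$-almost everywhere, to a function with values in $[-\infty,\infty]$.
\end{lem}
\begin{proof}
It is enough to show that $\{\arctan T\mid T\in\mc{T}\}$ is totally bounded in $L^2(\g)$. Given $\eps>0$, choose a finite dimensional subspace $V_0\cu H$ such that every point of $K$ is within $\eps$ of $V_0$.

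Each $F=\arctan T$ can be viewed as a function on a finite dimensional orthogonal sum $V_0\oplus V_1$, where $V_1$ depends on $T$. Maxima, minima and $\arctan$ do not increase Lipschitz constants. Hence $F$ is $1$-Lipschitz in the $V_0$-variable and $\eps$-Lipschitz in the $V_1$-variable. Let $F_0$ be its Gaussian average over $V_1$. By part~(1) of Theorem~\ref{inequalities}, the distance from $F$ to $F_0$ in $L^2(\g)$ is at most $\eps$.

The function $F_0$ is defined on the fixed space $V_0$, is $1$-Lipschitz, and is bounded by $\pi/2$. By the Arzel\`a-Ascoli Theorem and dominated convergence, such functions form a compact subset of $L^2(\g)$. As $\eps$ was arbitrary, the lemma follows.
\end{proof}

\begin{lem}\label{ae}
If $Y$ is boundedly precompact, every sequence in $\mc{P}$ has a subsequence that converges $(\s\otimes\g)$-almost everywhere, to a function with values in $[0,\infty]$.
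\end{lem}
\begin{proof}
Given a term $p$ as in \eqref{term} and $s\in\R$, define a function on $\Omega$ by
\[T_{p,s}:=\max_k\,\min\left\{t_k,\ \min_{x\in I_k}\frac{2(W_x-s)}{1+|x|^2}\right\}.\]
For $\la>0$, the inequality $E_{\la x}>e^{\la s+\la^2/2}$ is equivalent to $\la(1+|x|^2)<2(W_x-s)$. Consequently,
\begin{equation}\label{threshold}
p(\la,\omega)>e^{\la s+\la^2/2}\quad\Longleftrightarrow\quad\la<T_{p,s}(\omega).
\end{equation}

Consider the subset
\[K:=\left\{\frac{2x}{1+|x|^2}\ \Big|\ x\in Y\right\}\cup\{0\}\]
of the closed unit ball. For each $r>0$, the points $x\in Y$ with $|x|\leq r$ contribute a relatively compact set, and the others contribute vectors of norm at most $2/r$. So $K$ is relatively compact. Omitting those $t_k$ that are infinite, we see that each $T_{p,s}$ lies in the set $\mc{T}$ of Lemma~\ref{lattice}.

Let $(p^{(n)})$ be a sequence of terms. After passing to a diagonal subsequence, we may assume that $T_{p^{(n)},s}$ converges almost everywhere to a function $T_s$, for every $s\in\Q$. Since $\s$ has no atoms, Fubini's Theorem shows that almost every $(\la,\omega)$ satisfies $\la\neq T_s(\omega)$ for all $s\in\Q$. By \eqref{threshold}, for almost every $(\la,\omega)$ and each $s\in\Q$, the inequality $p^{(n)}(\la,\omega)>e^{\la s+\la^2/2}$ is then either eventually true or eventually false. The numbers $e^{\la s+\la^2/2}$ with $s\in\Q$ are dense in $(0,\infty)$, so $p^{(n)}(\la,\omega)$ converges in $[0,\infty]$.
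\end{proof}

\begin{proof}[Proof of Theorem~\ref{proper}]
Let $(p^{(n)})$ be a sequence in $\mc{P}_R$. By Lemma~\ref{ae}, we may assume that it converges almost everywhere to a function $f$. For $\s$-almost every $\la$, the functions $p^{(n)}_\la$ converge to $f_\la$ almost everywhere on $\Omega$. They are uniformly integrable by part~(2) of Lemma~\ref{no escape}, so Vitali's Theorem gives $\|p^{(n)}_\la-f_\la\|_1\to 0$. By part~(1) of the same lemma, these norms are bounded by $2\min\{2,C\la\}$, which is $\s$-integrable. Dominated convergence shows that $f\in\mc{L}$ and $\|p^{(n)}-f\|\to 0$.
\end{proof}

\section{Hyperbolicity.}\label{hyperbolicity}

In this section we use the weight
\[d\s_0(\la):=\one_{\{\la\leq 1\}}\,\frac{d\la}{\la}.\]
Let $Z\cu X(Y,\s_0)$ be the set of truncations $\ell_y^{\,t}$, with $y\in Y$ and $0<t\leq 1$.

\begin{lem}\label{dense}
Every point of $X(Y,\s_0)$ is at distance at most $140$ from $Z$.
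\end{lem}
\begin{proof}
It suffices to consider a term $p$. By \eqref{crude}, we have $a_p(\la)\to 1$ as $\la\to 0$. Hence
\[t:=\sup\{\la\in(0,1]\mid a_p(\la)\geq 1/2\}\]
is positive. Choose $\la_0\in(t/2,t]$ with $a_p(\la_0)\geq 1/2$, and let $y\in Y$ be provided by Proposition~\ref{main estimate}. Parts~(2) and~(3) of the proposition, together with \eqref{theta bounds}, give
\[\|p_\la-E_{\la y}\|_1\leq 24\log 4\cdot\la/\la_0\leq 67\la/t.\]
The scales $\la<t$ thus contribute at most $67$ to $\|p-\ell_y^{\,t}\|$.

Now let $\la_1\in(t,1]$ satisfy $a_p(\la_1)>0$, and set $\kappa_1:=\log(2/a_p(\la_1))$. Apply Proposition~\ref{main estimate} at the scale $\la_1$. Since densities have integral $1$, every $\la\in(t,1]$ satisfies
\[\tfrac12<1-a_p(\la)\leq 18\kappa_1\la/\la_1.\]
Letting $\la\to t$, we get $\kappa_1\geq\la_1/(36t)$, that is, $a_p(\la_1)\leq 2e^{-\la_1/(36t)}$. The remaining scales therefore contribute at most
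\[\int_t^1a_p(\la)\,\frac{d\la}{\la}\leq\int_1^\infty 2e^{-u/36}\,\frac{du}{u}\leq 72.\qedhere\]
\end{proof}

\begin{thm}\label{hyperbolic}
The space $X(Y,\s_0)$ is Gromov hyperbolic, with a constant independent of $Y$.
\end{thm}
\begin{proof}
Let $x,y\in Y$ and $0<s\leq t\leq 1$, and write $r:=|x-y|$. All error terms below are bounded by absolute constants. By \eqref{theta} and \eqref{theta bounds},
\[\|\ell_x^{\,s}-\ell_y^{\,t}\|=\int_0^{sr}\theta(u)\,\frac{du}{u}+\log\frac ts=2\log(1+sr)+\log\frac ts+O(1).\]
On the other hand, give $H\times(0,\infty)$ the metric of the upper half-space model of real hyperbolic space. The distance between $(x,1/s)$ and $(y,1/t)$ is
\[\operatorname{arcosh}\left(\frac{st}{2}\Big(r^2+\frac1{s^2}+\frac1{t^2}\Big)\right)=2\log(1+sr)+\log\frac ts+O(1).\]
Any four points of $H\times(0,\infty)$ lie in a finite dimensional real hyperbolic space. They satisfy Gromov's four-point condition with an absolute constant, see Chapter~III.H of \cite{BH}. This condition survives bounded additive errors, at the cost of a larger constant. It thus holds in $Z$ and, by Lemma~\ref{dense}, in $X(Y,\s_0)$.
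\end{proof}

\begin{rmk}
For $y\in Y$, the path $u\mapsto\ell_y^{\,t}$ with $t=e^{-u}$, $u\geq 0$, is a geodesic ray in $X(Y,\s_0)$. These rays are pairwise asymptotic, and the action in Proposition~\ref{action} permutes them. Their common endpoint is the fixed point at infinity mentioned in the introduction.
\end{rmk}

\section{Actions and embeddings.}\label{conclusion}

\begin{proof}[Proof of Theorem~A]
Closed subgroups of the isometry group of a proper metric space act properly, so (3) implies (2). By \cite{CDH}, a locally compact, second countable group with a continuous proper action on a median space has the Haagerup property. So (2) implies (1).

Assume (1), and let $G$ act properly by affine isometries on a real Hilbert space $H_1$. Passing to the closed linear span of the orbit of $0$, we may assume that $H_1$ is separable. To obtain a faithful action, let $H_2$ be the sum of countably many copies of the real left regular representation of $G$. Set $v:=(2^{-n}v_n)_{n\geq 1}\in H_2$, where $(v_n)$ is dense in the unit sphere of $L^2(G)$. The stabiliser of $v$ is trivial.

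Let $H:=H_1\oplus H_2$, $o:=(0,v)$ and $Y:=G\cdot o$. The action on $H$ is proper, so each bounded subset of $Y$ lies in the image of a compact subset of $G$. Hence $Y$ is boundedly precompact. By Proposition~\ref{basic} and Theorems~\ref{proper} and~\ref{hyperbolic}, the median space $X:=X(Y,\s_0)$ is proper, geodesic and Gromov hyperbolic.

Proposition~\ref{action} provides a continuous homomorphism $G\to\Isom X$. By \eqref{rho}, we have
\[\|g\ell_o-\ell_o\|=\rho(|go-o|).\]
This is positive for $g\neq 1$, and it tends to infinity as $g$ leaves compact sets. The homomorphism is therefore injective and a proper map. So it is an isomorphism of topological groups onto a closed subgroup, which proves~(3).
\end{proof}

\begin{proof}[Proof of Corollary~B]
All these groups have the Haagerup property \cite{CCJJV}. A proper action of a discrete group has finite stabilisers, so it is free when the group is torsion-free.
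\end{proof}

\begin{proof}[Proof of Theorem~C]
By \eqref{theta bounds}, the constant $c:=\int_0^\infty\theta(u)u^{-1-\alpha}\,du$ is finite. The measure $d\s(\la):=c^{-1}\la^{-1-\alpha}\,d\la$ is a weight, and a change of variable shows that $\rho(r)=r^{\alpha}$. By \eqref{rho}, the map $y\mapsto\ell_y$ is the required embedding into $X(Y,\s)$. The other assertions are Propositions~\ref{basic} and~\ref{action} and Theorem~\ref{proper}.
\end{proof}

\begin{proof}[Proof of Corollary~D]
Let $f$ be a coarse embedding of a proper metric space $M$ in a Hilbert space. A maximal $1$-separated subset $N\cu M$ is coarsely equivalent to $M$, and its bounded subsets are finite. Thus $f(N)$ is countable and its bounded subsets are finite, so Theorem~C applies to $f(N)$. Conversely, every median space embeds isometrically in an $L^1$ space, and the square root of an $L^1$ metric is a Hilbert metric; see \cite{CDH}.
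\end{proof}

\begin{proof}[Proof of Proposition~E]
Let $H$ be infinite dimensional, and use the weight $\s_0$. Fix $n\geq 1$. Given a nonempty finite set $S$ of pairwise orthogonal vectors of norm $n$, consider
\[p_S:=\max_{x\in S}\,(\ell_0\wedge\ell_x).\]
This is a term whenever $S\cup\{0\}\cu Y$, as all the sets $\{0,x\}$ contain $0$. For fixed $\la$, the variables $E_{\la x}$ with $x\in S$ are independent and identically distributed. Each exceeds $1$ with positive probability, so $\|(p_S)_\la-1\|_1\to 0$ as $\#S\to\infty$. These norms are at most $\theta(\la n)$. By dominated convergence, there is an integer $N_n$ such that $\|p_S-\ell_0\|\leq 1/n$ whenever $\#S=N_n$.

Now take mutually orthogonal sets $S_1,S_2,\dots$ of this kind, each of cardinality $N_n$. Set $q_k:=p_{S_1}\wedge\dots\wedge p_{S_k}$. For fixed $\la$, the variables $(p_{S_j})_\la$ are independent and identically distributed, and they take arbitrarily small values with positive probability. Hence $q_k$ decreases to $0$ almost everywhere. As $\s_0$ has infinite mass, monotone convergence gives an index $k_n$ with $\|q_{k_n}-\ell_0\|\geq n$. Set $Y_n:=S_1\cup\dots\cup S_{k_n}$.

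Bounded subsets of $Y:=\{0\}\cup\bigcup_nY_n$ are finite, so $X(Y,\s_0)$ is proper, geodesic and Gromov hyperbolic. For each $n$, the functions $q_1,\dots,q_{k_n}$ above are terms, and $q_{k+1}\in I(q_k,p_{S_{k+1}})$ for $k<k_n$. Thus the convex hull of the closed ball of radius $1/n$ about $\ell_0$ contains a point at distance at least $n$ from $\ell_0$. Every neighbourhood of $\ell_0$ contains these balls for all large $n$, so its convex hull is unbounded.
\end{proof}

\end{document}
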